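# The free energy in diluted multi-species spin glass models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Panchenko proved the Parisi formula for the multi-species Sherrington–Kirkpatrick model under a convexity assumption on the interactions. We compute the limiting free energy of the diluted analogues of this model with no convexity assumption. The number of species, the arity and the bounded interaction are arbitrary, provided that the spins enter with random signs. This covers the bipartite Viana–Bray model and every Boolean constraint problem with random literals, at all temperatures. The main new fact is that the hierarchical cavity recursion for Ising spins preserves kernels of hyperbolic signature. It also implies that the antiferromagnet and the spin glass on a sparse Erdős–Rényi graph have the same limiting free energy and ground state energy.

## 1. Introduction and main results

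Let $\mathscr S$ be a finite set of species, and let $\{1,\dots,N\}$ be partitioned into sets $I_s$ of sizes $N_s$, with $N_s/N\to\lambda_s>0$. In the multi-species SK model [5], all pairs of spins interact, with a variance that depends on their species. Panchenko [22] computed its free energy when the matrix of variances is nonnegative definite, and asked what happens without this assumption. The question was answered recently by Chen, Issa and Mourrat [9], and in greater generality in [7, 8]. We study it for diluted models, in which a spin takes part in a bounded number of interactions on average.

Fix $\alpha,L>0$, an integer $p\ge2$, and the law of a random vector $(s_1,\dots,s_p,\theta)$, where $s_j\in\mathscr S$ and $\theta:\{-1,1\}^p\to[-L,L]$. Take a Poisson$(\alpha N)$ number of independent copies of this vector. For the $a$th copy, choose independent indices $i(a,j)$, uniform in the species specified by its $j$th entry. Define
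$$
H_N(\sigma)=\sum_a\theta_a(\sigma_{i(a,1)},\dots,\sigma_{i(a,p)}),\qquad
F_N=\frac1N\,\mathbb E\log\sum_{\sigma\in\{-1,1\}^N}e^{H_N(\sigma)}.
$$
Smaller arities are included, since $\theta$ may ignore some arguments. Our main assumption is

**(S)** For each $j$, changing the sign of the $j$th argument of $\theta$ preserves the law of $(s_1,\dots,s_p,\theta)$.

It holds for the Viana–Bray model [24], where $\theta=Jx_1x_2$ with $J$ bounded and symmetric. It holds for $p$-SAT, where $\theta=-\beta\prod_j\mathbf 1(x_j=\epsilon_j)$ with independent random signs $\epsilon_j$. More generally, it holds for any function of randomly negated variables.

Mézard and Parisi [16] predicted a formula for the free energy of diluted models. Under a convexity condition, it was shown to be an upper bound in [13, 23], and variational principles over larger classes of objects were found in [21, 10]. The formula itself was recently proved in [19] for one-species models of even arity in the class of [23]. To our knowledge, no formula was known without convexity.

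To state ours, fix $r\ge1$ and let $m_k=k/r$. A *hierarchy* is a sequence $\omega_0,\dots,\omega_r$ of random elements of standard Borel spaces. We call $\omega_k$ its level $k$ and write $\mathscr F_k=\sigma(\omega_0,\dots,\omega_k)$. Independent hierarchies are combined level by level. For a function $Y$ of a hierarchy, set
$$
T_rY=Y,\qquad T_{k-1}Y=\frac1{m_k}\log\mathbb E\big(e^{m_kT_kY}\,\big|\,\mathscr F_{k-1}\big),\qquad T=T_0 .
$$
The operation $T$ is monotone and is additive over independent hierarchies. *Tilting by $Y$* means changing the law by the density $\prod_{k\ge1}\exp m_k(T_kY-T_{k-1}Y)$. If $T_k^Y$ is computed under the tilted law, then
$$
T_k(Y+Y')-T_kY=T_k^YY'. \tag{1}
$$

A *spin* is a hierarchy together with a function $x\in\{-1,1\}$ of it. A *field* is a hierarchy together with a bounded random function $h:\{-1,1\}\to\mathbb R$. An *intensity* $\nu$ consists of a field $h$ and a mass $c\ge0$. We view it as a measure of mass $c$ on the values of $\omega_0$, so that intensities can be added and scaled. Replacing $h(\sigma)$ by $h(-\sigma)$ gives an intensity $\check\nu$, and $\nu$ is *symmetric* if $\nu=\check\nu$.

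Let $H_\nu$ be the sum of a Poisson$(c)$ number of independent copies of $h$, this number being part of level $0$. Let $\sigma$ be an independent uniform sign at level $r$. For a spin $\pi$ with value $x$, independent of $h$, define
$$
\Phi(\nu)=\mathbb E\,TH_\nu(\sigma),\qquad \langle\nu,\pi\rangle=c\,\mathbb E\,Th(x).
$$
We denote by $\pi^\nu$ the spin $\sigma$ under the law tilted by $H_\nu(\sigma)$. It is the output of one step of the cavity recursion.

For families $\pi=(\pi_s)$ and $\nu=(\nu_s)$, write $\pi^\nu=(\pi^{\nu_s})$ and $\langle\nu,\pi\rangle=\sum_s\lambda_s\langle\nu_s,\pi_s\rangle$. Let
$$
U(\pi)=\alpha\,\mathbb E\,T\theta(x_1,\dots,x_p),
$$
where $(s_1,\dots,s_p,\theta)$ belongs to level $0$ and the $x_j$ are independent copies of $\pi_{s_j}$. Finally, let
$$
\mathscr P(\pi,\nu)=\log2+\sum_s\lambda_s\Phi(\nu_s)-\langle\nu,\pi\rangle+U(\pi).
$$

**Theorem 1.** *Under assumption (S),*
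$$
\lim_{N\to\infty}F_N=\inf\mathscr P(\pi^\nu,\nu), \tag{2}
$$
*where the infimum is over $r\ge1$ and all families $\nu$ of symmetric intensities.*

Since $\theta$ can be multiplied by a large constant, (2) also determines the ground state energy. In particular, it gives the maximal fraction of satisfiable constraints in every Boolean constraint problem with random literals.

To relate (2) to the Mézard–Parisi formula, take two families of spins $\pi',\pi$ and consider the fields
$$
h_j(\sigma)=\theta(x_1',\dots,x'_{j-1},\sigma,x_{j+1},\dots,x_p),
$$
with independent $x_i'\sim\pi'_{s_i}$ and $x_i\sim\pi_{s_i}$. Let $\nu_s[\pi',\pi]$ be $\alpha/\lambda_s$ times the sum over $j$ of the laws of $h_j$ restricted to the event $\{s_j=s\}$. Under (S) this intensity is symmetric. A telescoping sum gives
$$
\langle\nu[\pi',\pi],\pi'\rangle-\langle\nu[\pi',\pi],\pi\rangle=U(\pi')-U(\pi). \tag{3}
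$$
With $\nu[\pi]=\nu[\pi,\pi]$, the Mézard–Parisi functional is
$$
\mathscr P(\pi,\nu[\pi])=\log2+\sum_s\lambda_s\Phi(\nu_s[\pi])-(p-1)U(\pi). \tag{4}
$$
The usual convexity condition says that $U$ is concave under mixing of spins:

**(C)** $U(\pi')\le U(\pi)+\langle\nu[\pi],\pi'\rangle-\langle\nu[\pi],\pi\rangle$ for all $\pi,\pi'$.

**Theorem 2.** *Under assumption (C), with or without (S), $\lim F_N=\inf_{r,\pi}\mathscr P(\pi,\nu[\pi])$.*

For the models of [19], this is the result of that paper, which also allows unbounded interactions. Theorem 2 applies as well to $p$-SAT with odd $p$. We record two consequences of these theorems.

**Corollary 1.** *Assume (S), and let $\theta$ be independent of $(s_1,\dots,s_p)$. Then $\lim F_N$ is at most the limit for the one-species model with the same $\alpha$ and $\theta$. For the Viana–Bray and $p$-SAT models, equality holds whenever $p^{-1}\sum_j\mathbb P(s_j=s)=\lambda_s$ for all $s$.*

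Thus the bipartite Viana–Bray model with equal parts has the free energy of the ordinary one. For balanced dense models, see [6, 9].

**Corollary 2.** *For all $\alpha,\beta>0$, the one-species models $\theta=-\beta x_1x_2$ and $\theta=\beta Jx_1x_2$, with $J$ a uniform sign, have the same limiting free energy. Consequently, for the random multigraph $G_N$ with Poisson$(\alpha N)$ edges,*
$$
\lim_{N\to\infty}\frac{\mathbb E\,\mathrm{MaxCut}(G_N)}N=\frac\alpha2+\frac12\lim_{N\to\infty}\frac1N\,\mathbb E\max_\sigma\sum_{ij\in G_N}J_{ij}\sigma_i\sigma_j .
$$

Zdeborová and Boettcher [25] predicted that the maximum cut, the minimum bisection and the spin glass have the same ground state energy on random regular graphs. Corollary 2 is the Erdős–Rényi version of the statement about the maximum cut. It was known asymptotically for large degree [11].

In Section 2 we show that $\Phi$ is concave on symmetric intensities. This is a Poisson counterpart of the Gaussian result of [9, 14], proved by a different method, and its role in Theorem 1 follows [9]. In Sections 3 and 4 we show that, after a small perturbation, all multi-overlaps concentrate given the tree of replicas. Enriching a system by a cascade with many levels goes back to Mourrat [18], and our covariance estimate comes from stochastic localization [12]. For related recent methods, see [2, 7, 15, 19]; we use no result of these papers. Section 5 proves the upper bound by an adaptive interpolation in the spirit of [4]. Section 6 proves the lower bound by the Aizenman–Sims–Starr scheme [1], and Section 7 proves the corollaries.

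## 2. Concavity of the one-site functional

Call a symmetric kernel *hyperbolic* if it has the form
$$
K(u,v)=f(u)f(v)\big(1-P(u,v)\big),
$$
where $f>0$, the kernel $P$ is nonnegative definite and $P(u,u)<1$. Then $|P|<1$ and $K>0$. This class is stable under two operations.

*Powers.* For $0<\vartheta<1$ we have $1-(1-P)^\vartheta=\sum_{n\ge1}c_nP^n$ with $c_n\ge0$. By the Schur product theorem, $K^\vartheta$ is hyperbolic. This fact is classical; see [3, 17].

*Averages.* For random points $u,v$, let $\bar K(u,v)$ be the expectation of $K$ over independent copies of them. Then $\bar K=\bar f\otimes\bar f-\bar\Pi$, where $\bar\Pi$ is the average of the nonnegative definite kernel $(f\otimes f)P$. Since $\bar\Pi$ is nonnegative definite and $\bar K>0$, the kernel $\bar K$ is hyperbolic.

The recursion defining $T$ consists of exactly these two operations. For independent fields $h,h'$ and a uniform sign $\sigma$ at level $r$, let
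$$
\Psi(h,h')=T\big(h(\sigma)+h'(-\sigma)\big).
$$
We regard $\Psi$ as a kernel on the level-$0$ variables of the two fields.

**Lemma 1.** *If $\rho$ is a finite signed measure of total mass zero and $\|h\|_\infty$ is $|\rho|$-integrable, then $\iint\Psi\,d\rho\,d\rho\le0$.*

*Proof.* For deterministic functions $h,h'$, put $a=e^{h(1)}$ and $b=e^{h(-1)}$, and define $a',b'$ in the same way. The kernel
$$
K_r(h,h')=\frac12\sum_\sigma e^{h(\sigma)+h'(-\sigma)}=\frac{a+b}2\cdot\frac{a'+b'}2-\frac{a-b}2\cdot\frac{a'-b'}2
$$
is hyperbolic. Let $\mathbb E_k$ denote the average over level $k$ of both fields, and set $K_{k-1}=(\mathbb E_kK_k)^{m_{k-1}/m_k}$ for $k\ge2$. All these kernels are hyperbolic, and so is $\mathbb E_1K_1=e^{m_1\Psi}$. Hence
$$
m_1\Psi(h,h')=\log f(h)+\log f(h')-\sum_{n\ge1}\frac{P(h,h')^n}n .
$$
The bound $|\log f(h)|\le\|h\|_\infty$ is preserved at every step, so all terms are integrable. The first two integrate to zero, and each $P^n$ is nonnegative definite. ∎

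**Lemma 2.** *(a) For symmetric intensities $\nu,\nu'$,*
$$
\Phi(\nu')-\langle\nu',\pi^\nu\rangle\le\Phi(\nu)-\langle\nu,\pi^\nu\rangle .
$$
*(b) For every intensity $\nu$, we have $\Phi(\nu)\ge\Phi\big((\nu+\check\nu)/2\big)$.*

*Proof.* (a) Let $\mu=\nu'-\nu$ and $\nu_t=\nu+t\mu$. We differentiate the Poisson law in its intensity. By (1), the derivative of $\Phi(\nu_t)$ at $t=0$ is $\langle\nu',\pi^\nu\rangle-\langle\nu,\pi^\nu\rangle$. With $H=H_{\nu_t}$, the second derivative is
$$
\iint\mathbb E\big[T(H+h+h')-T(H+h)-T(H+h')+TH\big]\,\mu(dh)\,\mu(dh').
$$
Write $H=H_1+H_2$, where $H_1,H_2$ are independent copies of $H_{\nu_t/2}$. Since $\nu_t$ and $\mu$ are symmetric, we may evaluate $H_2$ and $h'$ at $-\sigma$ instead of $\sigma$. The second derivative then equals $\iint\Psi\,d\rho\,d\rho$, where
$$
\rho=\int\big[\mathrm{Law}(H_1+h)-\mathrm{Law}(H_1)\big]\,\mu(dh).
$$
It is nonpositive by Lemma 1.

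(b) Let $\rho$ be the law of $H_{\nu/2}$ and $\check\rho$ its reflection. Writing $\Psi$ also for the associated bilinear form, we have
$$
\Phi(\nu)=\Psi(\rho,\check\rho),\qquad \Phi\big((\nu+\check\nu)/2\big)=\Psi(\rho,\rho)=\Psi(\check\rho,\check\rho).
$$
Apply Lemma 1 to $\rho-\check\rho$. ∎

## 3. Perturbing the Hamiltonian

A *system* is a hierarchy whose level $r$ contains an independent uniform $\sigma\in\{-1,1\}^N$, together with a Hamiltonian $H$. All our unperturbed Hamiltonians are bounded by a multiple of a Poisson variable at level $0$. It is convenient to give level $0$ the small positive exponent $\gamma=1/r$, and to set
$$
X(H)=\frac1\gamma\log\mathbb E\,e^{\gamma TH}.
$$
The *Gibbs law* is obtained by tilting by $H$ and, in addition, reweighting level $0$ proportionally to $e^{\gamma TH}$.

If $|\Delta|$ is at most a constant times a Poisson variable of bounded mean, then
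$$
\gamma^{-1}\log\mathbb Ee^{\gamma\Delta}=\mathbb E\Delta+O(\gamma). \tag{5}
$$
For $H_N$, with all its disorder at level $0$, we have
$$
N^{-1}X(H_N)+\log 2=F_N+O(\gamma). \tag{6}
$$
Indeed, Azuma's inequality applies given the number of interactions, and the conditional mean of $TH_N$ is $L$-Lipschitz in that number.

The perturbation depends on small numbers $a,\varepsilon>0$ and on a finite set $\mathscr E$. Each $e\in\mathscr E$ specifies a level $1\le l_e<r$ and a field $h_e$ that depends only on the levels $l_e+1,\dots,r$. For each site $i$ we add the following independent variables:

- copies $h_{i,e}$ of the fields $h_e$;
- Bernoulli$(a)$ variables $y_{i,e}$ at level $l_e$;
- Brownian motions $(W^k_{i,e}(t))_{t\le\varepsilon}$ at level $k$, for $e\in\mathscr E\cup\{0\}$ and $1\le k<l_e$.

Here we use the conventions $y_{i,0}=\sigma_i$ and $l_0=r+1$. Given real parameters $z=(z_{s,e})$, let
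$$
V_z=\sum_i\Big(\sum_{e\in\mathscr E}y_{i,e}h_{i,e}(\sigma_i)+\sum_{e\in\mathscr E\cup\{0\}}y_{i,e}w_{i,e}\Big),\qquad
w_{i,e}=z_{s(i),e}+\sum_{k<l_e}W_{i,e}^k(\varepsilon),
$$
where $s(i)$ is the species of $i$. Define
$$
G(H)=\log2+\max_z\Big(\frac1NX(H+V_z)-\frac{|z|^2}{2\varepsilon}\Big).
$$
The *perturbed system* is $H+V_z$ at a maximizer $z$. Since $|\partial X/\partial z_{s,e}|\le N$, a maximizer exists and satisfies $|z_{s,e}|\le\varepsilon$.

For such $z$, the contribution of site $i$ to $V_z$ is bounded in absolute value by
$$
\bar V_i=\sum_{e\in\mathscr E}y_{i,e}\|h_e\|_\infty+\sum_{e\in\mathscr E\cup\{0\}}\Big(\varepsilon+\sum_{k<l_e}|W^k_{i,e}(\varepsilon)|\Big).
$$
This bound depends only on the added variables. By monotonicity, additivity and Jensen's inequality,
$$
\text{removing the perturbation at one site changes }T(H+V_z)\text{ by at most }\eta:=\log\mathbb Ee^{\bar V_i}. \tag{7}
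$$
Once $\mathscr E$ is chosen, we take $a,\varepsilon$ so small that $\eta\le1/r$ and $|z|^2/\varepsilon\le1/r$. Then
$$
G(H)=\log2+N^{-1}X(H)+O(1/r). \tag{8}
$$

In the rest of this section and in the next, expectations refer to the Gibbs law of the perturbed system. For a random vector $F\in\mathbb R^N$ and a $\sigma$-algebra $\mathscr G$, let
$$
\|F\|^2=\frac1N\sum_i\mathbb EF_i^2,\qquad
D_{\mathscr G}(F)^2=\mathbb E\max_{g\in[-1,1]^N}\mathrm{Var}\Big(\frac{g\cdot F}N\,\Big|\,\mathscr G\Big).
$$
The seminorm $D_{\mathscr G}$ is bounded by $\|\cdot\|$. It does not increase when $F$ is replaced by its conditional expectation given a larger $\sigma$-algebra. Write $y_e=(y_{i,e})_{i\le N}$.

**Lemma 3.** *There is a constant $C$, independent of $N$ and $H$, with the following properties.*

*(a) $\mathrm{Var}\big(N^{-1}\sum_{i\in I_s}y_{i,e}\big)\le C/N$ for all $s,e$.*

*(b) For each $k<r$, there is a $\sigma$-algebra $\mathscr F_k\subset\mathscr G_k\subset\mathscr F_{k+1}$ such that $D_{\mathscr G_k}(y_e)^2\le CN^{-1/2}$ whenever $l_e>k+1$.*

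*Moreover, $w_{i,e}$ is the sum of a centered Gaussian variable of variance at most $r\varepsilon$ and a variable bounded by $(r+1)\varepsilon$.*

*Proof.* Suppose that a parameter enters the Hamiltonian linearly, with a vector of coefficients $y$. Differentiating the recursion for $Y_k=T_k(H+V_z)$ gives
$$
\nabla Y_k=\mathbb E(y\,|\,\mathscr F_k),\qquad
\nabla^2Y_{k-1}=\mathbb E(\nabla^2Y_k\,|\,\mathscr F_{k-1})+m_k\mathrm{Cov}(\nabla Y_k\,|\,\mathscr F_{k-1}).
$$
The same holds for the step at level $0$. All exponents are at least $\gamma$, so at any stage the Hessian dominates $\gamma$ times the conditional covariance of $y$. At the maximizer, $\partial^2X/\partial z_{s,e}^2\le N/\varepsilon$, which proves (a).

For (b), condition on $\mathscr F_k$. Let $W$ be the vector of Brownian motions at level $k+1$, and let $y$ be the vector to which it is coupled. Let $Y(t,w)$ be the result of integrating out all remaining variables, given $W(t)=w$. Then
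$$
\partial_tY+\tfrac12\Delta Y+\tfrac12m_{k+1}|\nabla Y|^2=0 .
$$
Under the Gibbs law, $dW=m_{k+1}\nabla Y\,dt+dB$ for a Brownian motion $B$. The coordinates of the drift are bounded by one, which gives the last assertion of the lemma.

By Itô's formula, $d\nabla Y=\nabla^2Y\,dB$. Therefore
$$
\int_0^\varepsilon\mathbb E\|\nabla^2Y\|_{\mathrm{HS}}^2\,dt\le\mathbb E|y|^2\le N(|\mathscr E|+1).
$$
Choose $t$ at which the integrand is at most its average, and let $\mathscr G_k$ be generated by $\mathscr F_k$ and $(W(u))_{u\le t}$. Then $\mathbb E\|\mathrm{Cov}(y\,|\,\mathscr G_k)\|_{\mathrm{op}}\le C\sqrt N$, and (b) follows. ∎

## 4. Concentration of the multi-overlaps

A *tree* $\tau$ with $n$ leaves is an ultrametric array $\tau(\ell,\ell')\in\{0,\dots,r-1\}$, indexed by $\ell\ne\ell'$ in $\{1,\dots,n\}$. *Replicas along $\tau$* are $n$ copies of a hierarchy such that copies $\ell$ and $\ell'$ share the levels up to $\tau(\ell,\ell')$, with different branches evolving conditionally independently.

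Let $\mathbb E_\tau$ denote the average over the tree of $n$ samples from the Ruelle probability cascade with parameters $m_1<\dots<m_{r-1}$. We use two standard facts [20, Section 2.3]. First, $TY$ is the expected logarithm of the average of $e^Y$ over the cascade. Expanding the logarithm gives, for $\|Y\|_\infty<1$,
$$
T\log(1-Y)=-\sum_{n\ge1}\frac1n\,\mathbb E_\tau\,\mathbb E\Big(\prod_{\ell\le n}Y^\ell\,\Big|\,\mathscr F_0\Big). \tag{9}
$$
Second, $\tau(1,2)$ is uniform on $\{0,\dots,r-1\}$, and the array satisfies the Ghirlanda–Guerra identities. By these identities, a new replica creates a specified new branching vertex with conditional probability at most $1/r$. Hence a tree with $v$ branching vertices satisfies
$$
\mathbb P(\tau)\le r^{-v}. \tag{10}
$$

Let $l(\tau)$ be the first branching level of $\tau$, with $l(\tau)=r$ for a single leaf. For $k\le l(\tau)$, define
$$
F^\tau_i(k)=\mathbb E\Big(\prod_\ell\sigma_i^\ell\,\Big|\,\mathscr F_k\Big).
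$$
This is a martingale in $k$, bounded by one. The numbers $\delta_\tau(k)=\|F^\tau(k+1)-F^\tau(k)\|^2$ therefore satisfy
$$
\sum_{k<l(\tau)}\delta_\tau(k)\le1. \tag{11}
$$
Suppose that $1\le l=l(\tau)<r$, and let $\tau_c$ be the subtrees attached to the first branching vertex. Then $F^\tau_i(l)=\prod_cF_i^{\tau_c}(l)$. Comparing with the $\mathscr F_{l-1}$-measurable product $\prod_cF_i^{\tau_c}(l-1)$ gives
$$
\|F^\tau(l)-F^\tau(l-1)\|\le\sum_c\delta_{\tau_c}(l-1)^{1/2}. \tag{12}
$$

The next lemma fixes the perturbation.

**Lemma 4.** *For every $r$, one can choose $\mathscr E$, and then arbitrarily small $a,\varepsilon$, so that the following holds. For each tree $\tau$ with at most $r$ leaves and $1\le l=l(\tau)<r$, there are constants $c_e$, independent of $N$ and $H$, such that*
$$
\Big\|F^\tau(l-1)-\sum_{e:\,l_e=l}c_e\,\mathbb E(y_e\,|\,\mathscr F_{l-1})\Big\|\le\frac1r .
$$

*Proof.* Let $\mathscr X_l$ be the class of spins that depend only on the levels $l+1,\dots,r$, so that $\mathscr X_r=\{-1,1\}$. Fixing level $l+1$ turns an element of $\mathscr X_l$ into one of $\mathscr X_{l+1}$. Let $\mathscr A_r$ consist of all functions on $\mathscr X_r$. Let $\mathscr A_l$ be the algebra of functions on $\mathscr X_l$ generated by the averages $\mathbb E_{l+1}\varphi$ with $\varphi\in\mathscr A_{l+1}$. The quantity $F_i^\tau(l)$ is a fixed element of $\mathscr A_l$, evaluated at the spin $\sigma_i$ given $\mathscr F_l$.

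We claim that, for $l\ge1$, the algebra $\mathscr A_l$ lies in the uniformly closed linear span of the functions
$$
\psi_h(x)=\exp\big(m_lT_lh(x)\big),
$$
where $h$ is an independent field depending only on the levels $l+1,\dots,r$. This is clear for $l=r$. For the inductive step, take fields $h_1,\dots,h_d$ depending on the levels $l+2,\dots,r$. Let $h$ choose, at level $l+1$, the field $h_j$ with probability $a_j$ and the zero field otherwise. Then
$$
\psi_h=\Big(1+\sum_ja_j(\mathbb E_{l+1}\psi_{h_j}-1)\Big)^{m_l/m_{l+1}} .
$$
The exponent lies in $(0,1)$. Hence the mixed derivative in $a_1,\dots,a_d$ at zero is a nonzero multiple of $\prod_j(\mathbb E_{l+1}\psi_{h_j}-1)$. This derivative is a uniform limit of difference quotients, so the closed span contains all polynomials in the functions $\mathbb E_{l+1}\psi_{h_j}$. The claim follows by induction.

There are finitely many trees to consider. Choose $\mathscr E$ so that each $F_i^\tau(l)$ is uniformly within $1/(2r)$ of a linear combination of the variables $\psi_{i,e}=\psi_{h_e}(\sigma_i)$ with $l_e=l$.

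By (1), switching $y_{i,e}$ from $0$ to $1$ multiplies the Gibbs weight at level $l$ by $\frac a{1-a}e^{m_lw_{i,e}}\psi_{i,e}$, with $\psi_{i,e}$ evaluated at $y_{i,e}=0$. Since $w_{i,e}$ is $\mathscr F_{l-1}$-measurable,
$$
\mathbb E(y_{i,e}\,|\,\mathscr F_{l-1})=\frac a{1-a}\,e^{m_lw_{i,e}}\,\mathbb E\big((1-y_{i,e})\psi_{i,e}\,\big|\,\mathscr F_{l-1}\big).
$$
The variable $\psi_{i,e}$ is bounded, and Lemma 3 controls $w_{i,e}$. Therefore
$$
a^{-1}\mathbb E(y_{i,e}\,|\,\mathscr F_{l-1})-\mathbb E(\psi_{i,e}\,|\,\mathscr F_{l-1})\to0
$$
in $L^2$ as $a,\varepsilon\to0$, uniformly in $i$, $N$ and $H$. This proves the lemma. ∎

For replicas along a tree with $n$ leaves, the multi-overlap in species $s$ is
$$
Q_s=\frac1{N_s}\sum_{i\in I_s}\sigma_i^1\cdots\sigma_i^n .
$$

**Theorem 3.** *For $r\ge n$, with $C_n$ independent of $r$,*
$$
\limsup_{N\to\infty}\,\sup_H\,\mathbb E_\tau\mathrm{Var}(Q_s\,|\,\tau)\le C_n/r .
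$$

*Proof.* Trees that branch at level $0$ have probability at most $n^2/r$, and we discard them. Cut $\tau$ at its branching vertices into a trunk and at most $2n$ further segments. Reveal the segments one at a time, parents before children. The variance of $Q_s$ is the sum of the variances of the resulting martingale increments.

Consider a segment from a branching vertex at level $k$ to the first branching level $l$ of a subtree $\tau'$. Let $F=F^{\tau'}(l)$. The increment is
$$
N_s^{-1}\,g\cdot\big(F-F^{\tau'}(k)\big),
$$
where $g\in[-1,1]^N$ is determined by the variables already revealed. Given the first $k$ levels of the path, the segment is independent of these variables. By the law of total variance, the variance of the increment is at most $(N/N_s)^2$ times
$$
D_{\mathscr F_k}(F)^2\le\delta_{\tau'}(k)+D_{\mathscr G_k}(F)^2 .
$$
If $\tau'$ is a leaf, then $F=\sigma$, and the last term tends to zero by Lemma 3. Otherwise, (12) gives
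$$
D_{\mathscr G_k}(F)\le\sum_c\delta_{\tau'_c}(l-1)^{1/2}+D_{\mathscr G_k}\big(F^{\tau'}(l-1)\big).
$$
The last term vanishes if $l=k+1$. If $l>k+1$, then $\mathscr G_k\subset\mathscr F_{l-1}$, and Lemmas 3(b) and 4 bound it by $1/r$ plus a quantity that tends to zero with $N$. The trunk is treated in the same way, with $g$ the indicator of $I_s$ and Lemma 3(a) in place of Lemma 3(b).

Up to an error $C_n/r^2$ and one that vanishes with $N$, the variance is thus at most $C_n$ times a sum of terms $\delta_{\tau''}(k)$ and $\delta_{\tau''}(k-1)$. In each term, $k$ is the level of a branching vertex and $\tau''$ is a subtree attached to it.

Fix the shape of the tree, with $v$ branching vertices, and fix the levels of all of them except this one. The sum over $k$ is at most one, by (11). The other levels can be chosen in at most $r^{v-1}$ ways. By (10), each term has average at most $C_n/r$. ∎

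From now on, $o(1)$ denotes a quantity that tends to zero as $N\to\infty$ and then $r\to\infty$, uniformly over systems. Let $R_s$ be the spin $\sigma_i$ under the Gibbs law of the perturbed system, where $i$ is uniform in $I_s$ and is added to level $0$. Let $T^*$ denote $T$ under this Gibbs law.

**Proposition 1.** *Fix $d$, $M$ and species $t_1,\dots,t_d$. Let $\Theta$ be a function of $d$ signs and of an independent hierarchy $\omega'$, with $|\Theta|\le M$. Then, uniformly in $\Theta$,*
$$
\mathbb E\,\Big|\,\mathbb E'\,T^*\Theta(\sigma_{i_1},\dots,\sigma_{i_d})-\mathbb E\,T\Theta(x_1,\dots,x_d)\Big|=o(1). \tag{13}
$$
*Here $\mathbb E'$ averages over $\omega_0'$ and independent uniform indices $i_j\in I_{t_j}$, and the $x_j$ are independent copies of $R_{t_j}$.*

*Proof.* Apply (9) to $Y=1-e^{\Theta-M}$. The series converges geometrically, so it suffices to compare the terms with a given $n$. Given $\tau$, average over the replicas of $\omega'$, and expand the resulting function of $nd$ signs in monomials. The coefficients are bounded by one.

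In the first term of (13), averaging a monomial over the indices gives the conditional expectation, given $\mathscr F_0$, of a product of at most $d$ multi-overlaps of subsets of the replicas. In the second term, the same monomial gives the product of their means given $\tau$. Theorem 3 shows that the difference is $o(1)$ in $L^1$. ∎

## 5. Upper bound via adaptive interpolation

We first reduce to rational proportions. Changing the sizes of the species by $\delta N$ changes $F_N$ by $O(\delta)$, as one sees by coupling the interactions. The functional (4) is continuous in $\lambda$, uniformly in $r$ and $\pi$.

For (2), note that $\Phi(\nu_s)-\langle\nu_s,\pi^{\nu_s}\rangle\ge0$, by Lemma 2(a) with $\nu'=0$. Also, $U$ does not depend on $\lambda$, and $|U|\le\alpha L$. Multiplying each $\lambda_s$ by a factor in $[1-\delta,1+\delta]$ therefore multiplies $\mathscr P(\pi^\nu,\nu)+\alpha L$ by a factor in the same interval. So the infimum in (2) is also continuous in $\lambda$.

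Hence we may assume that $K_s=\lambda_sK$ is an integer for some fixed $K$, that $K$ divides $N$, and that $N_s=\lambda_sN$.

A hierarchy of depth $r_0$ can be regarded as one of any depth $r$ divisible by $r_0$, by inserting trivial levels. In this section $r\to\infty$ along such multiples.

**Proposition 2.** *For every family of spins $\pi$, there is a family $\nu$, depending on $N$ and $r$, such that*
$$
F_N\le\mathscr P(\pi,\nu)+o(1).
$$
*Under (S), it can be taken symmetric. Under (C), one can take $\nu=\nu[\pi]$.*

*Proof.* Consider the system with a Poisson$(t\alpha N)$ number of interactions and an independent copy of $H_{\nu_s}(\sigma_i)$ at each site $i\in I_s$. Denote its value of $G$ by $G(t,\nu)$. Let $z$ and $R$ be the maximizer and the spins of its perturbed version.

Keep $z$ fixed. Adding independent terms $\Theta$, bounded by $L$, at Poisson rate $c$ changes $X$ at the rate
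$$
c\gamma^{-1}\,\mathbb E\big(e^{\gamma T^*\Theta}-1\big)=c\big(\mathbb E\,T^*\Theta+O(\gamma)\big).
$$
The second derivatives in the intensities are bounded by a constant $C_N$. Let $\mu$ be a family of fields bounded by $L$, with masses at most $p\alpha/\lambda_s$. Using Proposition 1 for the interactions, and $z$ as a competitor in the maximum, we obtain
$$
G(t-\delta,\nu+\delta\mu)\ge G(t,\nu)+\delta\big(\langle\mu,R\rangle-U(R)+o(1)\big)-C_N\delta^2 .
$$

Choose $\mu=\nu[R,\pi]$, which is symmetric under (S). By (3),
$$
\langle\mu,R\rangle-U(R)=\langle\mu,\pi\rangle-U(\pi).
$$
Under (C), we may choose $\mu=\nu[\pi]$ instead, and the left side is then at least the right side.

Start from $(t,\nu)=(1,0)$ and make $1/\delta$ such steps, with $C_N\delta\le1/r$. We arrive at a family $\nu$ such that
$$
G(1,0)\le G(0,\nu)-\langle\nu,\pi\rangle+U(\pi)+o(1).
$$
By (6) and (8), $G(1,0)=F_N+o(1)$. At $t=0$ the sites are independent, so (5) and (8) give $G(0,\nu)=\log2+\sum_s\lambda_s\Phi(\nu_s)+o(1)$. ∎

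This proves the upper bound in Theorem 2. For Theorem 1, let $\nu^*$ be a symmetric family and apply the proposition to $\pi=\pi^{\nu^*}$. Lemma 2(a) gives
$$
F_N\le\mathscr P(\pi^{\nu^*},\nu)+o(1)\le\mathscr P(\pi^{\nu^*},\nu^*)+o(1).
$$

## 6. Lower bound via the Aizenman–Sims–Starr scheme

Let $G_N=G(H_N)$. Let $z$ and $R$ be the maximizer and the spins of the perturbed system on $N$ sites. We use neither (S) nor (C) in the next two lemmas.

We first observe that (13) remains true, *with the same $R$*, after two modifications of this system.

(i) One may remove a Poisson family of interactions of bounded mean $c$. The new Gibbs law is the old one conditioned on the absence of these interactions. This is a level-$0$ event of Gibbs probability at least $\exp(-ce^{\gamma L})$.

(ii) One may remove the perturbation at one site. By (1) and (7), this changes $T^*\Theta$ by at most $2\eta$, and it changes the density of level $0$ by a factor of at most $e^{2\gamma\eta}$.

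Below we apply (13) to sums of a Poisson number of interactions. This is justified by conditioning on that number and truncating it.

**Lemma 5.** $(N+K)G_{N+K}-NG_N\ge K\,\mathscr P(R,\nu[R])+o(1)$.

*Proof.* Add $K_s$ new sites to each species. In the larger system, the number of interactions involving only old sites has mean
$$
\alpha(N+K)\Big(\frac N{N+K}\Big)^p=\alpha N-(p-1)\alpha K+O(1/N).
$$
Let $H'$ consist of these interactions and the perturbation $V_z$ on the old sites.

The system on $N$ sites is obtained from $H'$ by adding a Poisson number of interactions with mean $(p-1)\alpha K+O(1/N)$. By (i), (1), (5) and additivity,
$$
X(H_N+V_z)-X(H')=(p-1)K\,U(R)+o(1).
$$

In the larger system we use the same $z$. By (7), the perturbation at the new sites can be dropped at a cost $o(1)$. With probability $1-O(1/N)$, no interaction contains two new indices. A new site of species $s$ appears in position $j$ of a Poisson number of interactions, with mean $\alpha\,\mathbb P(s_j=s)/\lambda_s+O(1/N)$.

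Apply (13) to the sum of these interactions, treating the new spins as part of level $r$ of $\omega'$. Once the old spins are replaced by independent copies of $R$, the new sites are independent and receive fields of intensity $\nu_s[R]$. Thus
$$
X(H_{N+K}+V_z)-X(H')=\sum_sK_s\Phi(\nu_s[R])+o(1).
$$
The quadratic penalty increases by $K|z|^2/(2\varepsilon)=o(1)$. Subtract the two displays and use (4). ∎

The next lemma says that $R$ almost solves the cavity equations.

**Lemma 6.** *Let $\nu=\nu[R]$. Uniformly over intensities $\mu$ of mass one whose field $h$ is bounded by $L$,*
$$
\langle\mu,R_s\rangle=\langle\mu,\pi^{\nu_s}\rangle+o(1).
$$

*Proof.* The perturbed system is exchangeable within each species. Hence, for any fixed $i\in I_s$, the left side equals $\mathbb E\,T^*h(\sigma_i)$. Removing the perturbation at $i$ changes this by $o(1)$, as in (ii).

Let $\Theta$ be the sum of the interactions containing $i$. Let $T^\circ$ refer to the Gibbs law after these are removed as well. Under that law, $\sigma_i$ is an independent uniform sign at level $r$. Restoring $\Theta$ reweights level $0$ proportionally to $e^{\gamma T^\circ\Theta}$, which is a change of $O(\gamma)$ in total variation. By (1),
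$$
\langle\mu,R_s\rangle=\mathbb E\big[T^\circ(\Theta+h(\sigma_i))-T^\circ\Theta\big]+o(1).
$$
By (i) and (ii), we can apply (13) to both terms. Repetitions of the index $i$ have probability $O(1/N)$. The result is
$$
\mathbb E\big[T(H_{\nu_s}(\sigma)+h(\sigma))-TH_{\nu_s}(\sigma)\big]+o(1),
$$
and this expectation equals $\langle\mu,\pi^{\nu_s}\rangle$ by (1). ∎

*Proof of Theorems 1 and 2.* By (6) and (8), $G_N=F_N+O(1/r)$. Also,
$$
\liminf_NG_N\ge\frac1K\liminf_N\big((N+K)G_{N+K}-NG_N\big).
$$
Lemma 5, followed by $r\to\infty$, now gives the lower bound in Theorem 2.

Under (S), the family $\nu=\nu[R]$ is symmetric. Lemma 6 gives $\langle\nu,R\rangle=\langle\nu,\pi^\nu\rangle+o(1)$. Applied to $\nu[\pi^\nu,R]$ and combined with (3), it also gives $U(R)=U(\pi^\nu)+o(1)$. Therefore
$$
\mathscr P(R,\nu[R])=\mathscr P(\pi^\nu,\nu)+o(1),
$$
and Lemma 5 gives the lower bound in Theorem 1. ∎

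## 7. Proofs of the corollaries

For one species and $\theta=Jx_1x_2$, the expansion (9) gives
$$
U(\pi)=\alpha\,\mathbb E\log\cosh J-\alpha\sum_{n\ge1}\frac{\mathbb E(-\tanh J)^n}n\,\mathbb E_\tau\Big(\mathbb E\prod_{\ell\le n}x^\ell\Big)^2. \tag{14}
$$
For $p$-SAT, with $\epsilon$ a uniform sign, it gives
$$
U(\pi)=-\alpha\sum_{n\ge1}\frac{(1-e^{-\beta})^n}n\,\mathbb E_\tau\Big(\mathbb E\prod_{\ell\le n}\mathbf 1(x^\ell=\epsilon)\Big)^p. \tag{15}
$$
The inner expectations are affine under mixing of spins, and those in (15) are nonnegative. So (C) holds for $p$-SAT with any $p$, and for (14) when $J$ is symmetric or nonpositive.

*Proof of Corollary 1.* Restricting (2) to families in which all $\nu_s$ are equal gives the one-species formula. This proves the inequality.

For the converse, interpolate the Poisson intensity of the interactions toward the model in which $s_1=\dots=s_p=s$ with probability $\lambda_s$. That model is a disjoint union of one-species models of density $\alpha$.

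Expand the logarithm as in (14) and (15), now with ordinary Gibbs replicas $\langle\cdot\rangle$. Adding an interaction of type $(s_1,\dots,s_p)$ changes the expected logarithm of the partition function by
$$
\mathrm{const}-\sum_nc_n\,\mathbb E\Big\langle\prod_jA_{n,s_j}\Big\rangle,\qquad c_n\ge0 .
$$
Here $A_{n,s}$ is the average of $\prod_\ell\sigma_i^\ell$ over $i\in I_s$, or the average of $\prod_\ell\mathbf 1(\sigma_i^\ell=\epsilon)$ over $i\in I_s$ and $\epsilon$. In both cases
$$
\prod_jA_{n,s_j}\le\frac1p\sum_jA_{n,s_j}^p .
$$
By assumption, the average of the right side over the types is $\sum_s\lambda_sA_{n,s}^p$. Hence the free energy does not increase along the interpolation. ∎

*Proof of Corollary 2.* Theorem 2 applies to both models. For any spin $\pi$, the intensity $\nu[\pi]$ of the spin glass is the symmetrization of that of the antiferromagnet. By Lemma 2(b), the term $\Phi$ in (4) is at least as large for the antiferromagnet. By (14), so is the term $-U$, because the odd terms of the series are absent for the spin glass. Thus the functional of the antiferromagnet dominates that of the spin glass.

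Now multiply $\pi$ by an independent uniform sign at level $0$. This leaves the spin glass functional unchanged and makes the two functionals equal. So their infima coincide.

The statement about ground states follows by letting $\beta\to\infty$, since a cut has size $\frac12\sum_{ij\in G_N}(1-\sigma_i\sigma_j)$. ∎

## 8. Some open questions

Lemma 2 uses three properties of the model: the spins take two values, the fields are symmetric, and their number is Poisson. The arguments of Sections 3 and 4 do not use the last two. It would be interesting to find the formula that replaces (2) in a deterministic external field, where the analogous concavity fails already for dense models [18], or for Potts spins.

On random regular graphs the number of fields is fixed, and splitting them into two independent halves no longer proves Lemma 2(b). The conjecture of [25] therefore remains outside the reach of our argument, both for the maximum cut and for the minimum bisection.

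Finally, Theorem 1 concerns bounded interactions. Its zero-temperature limit locates the density at which a positive fraction of the constraints must be violated, but it does not show that exact satisfiability ends at the same density. We also do not know when the infimum in (2) is attained at a finite depth.
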